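\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}

\newcommand{\SU}{{\rm SU}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Spectral gaps for random elements of $\SU(n)$ in a triply exponential range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g_1,\ldots,g_k$ be independent Haar distributed elements of $\SU(n)$. We show that with probability at least $1-1/k$ one has $\|\pi(g_1)+\ldots+\pi(g_k)\| \ll_n \sqrt{k}\,\big((\log k)^6+\sqrt{\log\log\log (100+\dim \pi)}\big)$ for all non-trivial irreducible representations $\pi$ at once. In particular, $k$ random elements have a uniform spectral gap in all such representations of dimension up to $\exp\exp\exp(ck)$, where $c=c_n>0$.
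\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result}

Given elements $g_1,\ldots,g_k$ of a compact group $G$, the spectral gap problem is to bound the norm of $\pi(g_1)+\ldots+\pi(g_k)$ as $\pi$ runs through the non-trivial irreducible unitary representations of $G$. For independent Haar distributed elements there is a general estimate, which is the modern form of the Alon--Roichman theorem \cite{AR, Tr}: for each $\pi$ one has
\begin{equation}\label{general}
\Big\|\sum_{i=1}^k \pi(g_i)\Big\| \ll \sqrt{k\log (2\dim\pi)}
\end{equation}
with probability close to $1$. A second moment calculation shows that the factor $\sqrt{k}$ is necessary. The bound \eqref{general} is non-trivial for $\dim \pi\leq \exp(ck)$. In this generality some restriction on the dimension is needed: Lovett, Moore and Russell \cite{LMR} found finite groups and irreducible representations of dimension $\exp\exp(O(k))$ for which the norm equals $k$ with high probability.

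For a fixed group $\SU(n)$ no restriction is expected. A tuple is said to have a \emph{spectral gap} if $\sup_{\pi\neq 1}\|\sum_i (\pi(g_i)+\pi(g_i^{-1}))\|<2k$, and the \emph{spectral gap conjecture} of Gamburd, Jakobson and Sarnak \cite{GJS}, formulated for $\SU(2)$, asserts that almost every tuple with $k\geq 2$ has one. The question grew out of the Ruziewicz problem on invariant means \cite{Dr} and the problem of distributing points on the sphere \cite{LPS}. It reappears in quantum computation, where the same norms measure the efficiency of a set of gates \cite{HRC} and its quality as a tensor product expander \cite{HH}.

The first tuples in $\SU(2)$ with a spectral gap came from automorphic forms \cite{Dr, LPS}. Bourgain and Gamburd \cite{BG1, BG2} proved that every tuple with algebraic entries which generates a dense subgroup of $\SU(n)$ has a spectral gap, and Benoist and de Saxc\'e \cite{BdS} extended this to all compact simple Lie groups. These tuples form a null set. The set of all $k$-tuples in $\SU(2)$ with a spectral gap has measure $0$ or $1$, by Fisher \cite{Fi} for $k\geq 3$ and by Pikhurko and Sakamoto \cite{PS} for $k=2$, but it is not known which. For generators of an arbitrary dense subgroup, Varj\'u \cite{Va} obtained a gap that decays like a power of $\log\dim\pi$.

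More is known in two neighbouring situations. Random pairs are expanding in finite simple groups of Lie type of bounded rank \cite{BGGT}; see \cite{BB} for recent results that are uniform in the generators. And when $n\to\infty$, the theory of strong convergence \cite{BC, MdlS, CGV} determines the norm asymptotically in representations whose dimension is at most exponential in a power of $n$. For fixed $n$, however, the range in which a constant gap is known for random elements appears to be still the singly exponential one given by \eqref{general}; see \cite{DS} for explicit versions.

In this article we replace the logarithm in \eqref{general} by a triple logarithm. Write $\log_3 x=\log\log\log(100+x)$.

\begin{theorem}\label{thm1}
Let $n,k\geq 2$, and let $g_1,\ldots,g_k$ be independent Haar distributed elements of $\SU(n)$. With probability at least $1-1/k$ the bound
$$\Big\|\sum_{i=1}^k\pi(g_i)\Big\| \ll \sqrt{k}\,\Big((\log k)^6+\sqrt{\log_3\dim\pi}\Big)$$
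holds simultaneously for all non-trivial irreducible unitary representations $\pi$ of $\SU(n)$. The implied constant depends only on $n$.
\end{theorem}

Thus there is $c=c_n>0$ such that for $0<\lambda<1$ and $k\geq k_0(n,\lambda)$ we have, with probability at least $1-1/k$,
\begin{equation}\label{range}
\Big\|\frac1k\sum_{i=1}^k\pi(g_i)\Big\|\leq\lambda \qquad\text{whenever } 1<\dim\pi\leq\exp\exp\exp(c\lambda^2k).
\end{equation}
By \cite{LMR}, no argument that applies to all compact groups can reach this range. The irreducible constituents of $g\mapsto g^{\otimes t}\otimes\bar g^{\otimes t}$ have dimension at most $(2t+n)^{n^2}$, so $O_{n,\lambda}(\log_3 t)$ random gates form a $t$-copy tensor product expander with parameter $\lambda$ in the sense of \cite{HH}. Likewise $O(\log_3 t)$ random rotations have a constant gap on all spherical harmonics of degree between $1$ and $t$.

Theorem \ref{thm1} does not settle the spectral gap conjecture, since the number of elements still has to grow with $\dim \pi$. The triple logarithm enters at a single place, Proposition \ref{prop} below.

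\subsection{Deleting generators}

Consider the graph on $\SU(n)$ in which $x$ is joined to the points $g_i^{\pm1}x$. Let $Z$ be a set that can be covered by $e^s$ balls of radius $e^{-T}$, where $T\asymp\log\dim\pi$ and the ratio $A=T/s$ is large. The bulk of the proof consists in showing that the graph induced on $Z$ has average degree $O(\log\log T)$.

If the average degree is large, then $Z$ contains an approximate cycle, that is, a word of length $O(s)$ whose value is within about $e^{-T}$ of the identity. Over a large finite field such coincidences are ruled out by the Schwartz--Zippel lemma, as in \cite{BGGT}. In a Lie group, a polynomial of degree $s$ may be smaller than $e^{-T}$ on a set of measure $e^{-T/s}$. A union bound over $e^{O(s)}$ words therefore requires $T\gg s^2$, which is the range of the theorem of Kaloshin and Rodnianski \cite{KR}.

The loss, however, depends only on the degree in \emph{one} of the variables. If a generator $y$ occurs $M$ times in a word, the exceptional set of $y$ has measure about $e^{-T/M}$. When $M$ is somewhat smaller than $A$, the union bound works, and it shows that each such approximate relation remains valid when $y$ is exchanged for an arbitrary element of the group.

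Now delete from $Z$ the edges labelled $y$. There are two possibilities.

Case 1: Balls in the remaining graph grow exponentially up to size $e^{s/M}$. By passing from ball to ball along the deleted edges, we find an approximate cycle in which $y$ occurs only $O(M)$ times. An inspection of a leading coefficient shows that this relation cannot hold for all values of $y$. So this case is impossible.

Case 2: Some ball stops growing earlier. It is then a much smaller set than $Z$, and its average degree is smaller only by a bounded amount. With our choice of parameters, $A$ is replaced by $A^{11/10}$.

Since $A\leq T$, Case 2 can occur only $O(\log\log T)$ times in succession, and this bounds the degree. Two points need care in Case 1. The subwords between consecutive occurrences of $y^{\pm 1}$ must stay away from the centre of the group. Also, exchanging $y$ costs precision, so we first have to locate a long range of scales over which $Z$ hardly changes. The details occupy Sections \ref{aux}--\ref{rec}.

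By the trace inequality of Section \ref{trace}, the bound on the degree implies that all but a small proportion of the eigenvalues of $\sum_i(\pi(g_i)+\pi(g_i^{-1}))$ have the expected size. In Section \ref{end} we remove the exceptional eigenvalues by splitting the generators repeatedly into two independent halves. No sum-product theorem is used.

\section{The trace inequality}\label{trace}

Let $G=\SU(n)$, let $m$ be its Haar probability measure, and let $\|\cdot\|$ be the operator norm. Implied constants depend only on $n$. The constants $c_1,c_2,\ldots$ also depend only on $n$, and each is large in terms of the preceding ones. Theorem \ref{thm1} is trivial for bounded $k$, so we assume throughout that $k$ is large in terms of $n$.

For $u\in G$ let $d(u)$ be the minimum of $\|u-\zeta\|$ over the $n$ central elements $\zeta\in G$. Then $d(u^{-1})=d(u)$ and $d(uv)\leq d(u)+d(v)$. Since $\det u=1$, two of the eigenvalues of $u$ are at distance $\gg d(u)$ from each other.

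A \emph{word} is a formal product of the $2k$ letters $g_i^{\pm1}$; we use the same symbol for its value in $G$. An \emph{edge} with label $i$ is a pair $(x,i)$ with $x\in G$, and its endpoints are $x$ and $g_ix$. For a Borel set $Z\subseteq G$ put
$$e(Z)=\sum_{i=1}^k m(Z\cap g_i^{-1}Z).$$
This is the measure of the edges with both endpoints in $Z$. Let $\deg_Z(x)$ be the number of letters $\gamma$ with $\gamma x\in Z$. Then
\begin{equation}\label{degree}
\int_Z\deg_Z\,dm=2e(Z),\qquad e(Z)-e(Z\setminus U)\leq\int_U\deg_Z\,dm\quad (U\subseteq Z).
\end{equation}
We identify ${\rm Mat}_n(\mathbb C)$ with $\mathbb R^{2n^2}$. For $T\in\mathbb N$, a \emph{$T$-cube} is a half-open dyadic cube of side $2^{-T}$. A Borel set $Z\subseteq G$ is called \emph{$(T,A)$-small} if $T\geq A$ and $Z$ meets at most $\exp(T/A)$ of the $T$-cubes.

We need a crude bound for characters.

\begin{lemma}\label{char}
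The character $\chi$ of an irreducible representation of $G$ of dimension $D$ satisfies $\chi(u)\ll d(u)^{-n^2}D^{1-1/n^2}$ for all non-central $u\in G$.
\end{lemma}

\emph{Proof.} Let $\xi_1,\ldots,\xi_n$ be the eigenvalues of $u$; by continuity we may assume that they are distinct. By Weyl's formulae there are integers $l_1>\ldots>l_n$ such that
$$\chi(u)=\frac{\det(\xi_a^{l_b})}{\prod_{a<a'}(\xi_a-\xi_{a'})},\qquad D\asymp\prod_{b<b'}(l_b-l_{b'})\leq (l_1-l_n)^{n^2}.$$
Split the eigenvalues into two non-empty groups, of sizes $p$ and $n-p$, at distance $\gg d(u)$ from each other. Apply Laplace expansion along the rows of the first group. Each minor, divided by the Vandermonde determinant of its group, is a character of ${\rm U}(p)$ or ${\rm U}(n-p)$, and is bounded by the corresponding dimension. Hence
$$\chi(u)\ll d(u)^{-n^2}D\sum_{|J|=p}\ \prod_{b\in J,\ b'\notin J}|l_b-l_{b'}|^{-1}.$$
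In each product all differences are at least $1$, and one of them is at least $(l_1-l_n)/2$. \qed

\medskip

Let $\pi$ be a non-trivial irreducible representation of dimension $D$, and let $\omega\in\mathbb C$ with $|\omega|=1$. For a non-empty set $I\subseteq\{1,\ldots,k\}$ we consider the Hermitian matrix
\begin{equation}\label{defS}
S_I=\sum_{i\in I}\big(\omega\pi(g_i)+\bar\omega\pi(g_i^{-1})\big).
\end{equation}
Given $A\geq1$, put
\begin{equation}\label{defT}
T=\Big\lfloor\frac{\log D}{4n^4}\Big\rfloor,\qquad \ell=\Big\lfloor\frac{T}{4A\log k}\Big\rfloor .
\end{equation}

\begin{lemma}\label{few}
Assume that $\ell\geq1$, and let $\Lambda\geq1$ be such that $e(Z)\leq\Lambda m(Z)$ for all $(T,A)$-small sets $Z$. Then $S_I$ has $O(4^{-\ell}D)$ eigenvalues of absolute value greater than $12\sqrt{\Lambda|I|}$.
\end{lemma}

\emph{Proof.} Put $\theta=6\sqrt{\Lambda|I|}$, and let $\mathcal Af(x)=\sum_\gamma f(\gamma x)$, where $\gamma$ runs through the letters $g_i^{\pm1}$ with $i\in I$. We first show that the compression of $\mathcal A$ to $L^2(Z)$ has norm at most $\theta$ if $Z$ is $(T,A)$-small. This is the familiar bound for the spectral radius of a graph all of whose subgraphs are sparse (cf.\ \cite{Ha}).

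Let $Z_0=Z$ and $Z_{\nu+1}=\{x\in Z_\nu\mid\deg_{Z_\nu}(x)>4\Lambda\}$. Each $Z_\nu$ is $(T,A)$-small, so $m(Z_{\nu+1})\leq m(Z_\nu)/2$ by \eqref{degree}. For almost every $x\in Z$ there is thus a last index $\nu(x)$ with $x\in Z_{\nu(x)}$, and at most $4\Lambda$ letters $\gamma$ satisfy $\gamma x\in Z_{\nu(x)}$. For $f\in L^2(Z)$, symmetry and the Cauchy--Schwarz inequality give
$$|\langle \mathcal Af,f\rangle|\leq2\int_Z\ \sum_{\gamma x\in Z_{\nu(x)}}|f(x)f(\gamma x)|\,dm(x)\leq2\sqrt{4\Lambda}\sqrt{2|I|}\,\|f\|_2^2\leq\theta\|f\|_2^2 .$$

Now let $U=\{u\in G\mid d(u)\leq2^{1-T}\}$, and let $Z$ be the union of the sets $wU$ over all words $w$ of length at most $\ell$. It meets $O((2k+1)^\ell)$, hence at most $k^{4\ell}\leq\exp(T/A)$, of the $T$-cubes. The functions $\mathcal A^r\mathbf 1_U$ with $r\leq\ell$ are supported in $Z$. Summing over the words of length $2\ell$ in the letters $g_i^{\pm1}$, $i\in I$, we get
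$$\sum_w m(U\cap w^{-1}U)=\|\mathcal A^\ell\mathbf 1_U\|_2^2\leq\theta^{2\ell}m(U).$$
A word with $d(w)\leq2^{-T}$ contributes $\gg m(U)$, so there are $O(\theta^{2\ell})$ such words. For every other word, Lemma \ref{char} and \eqref{defT} give $\tr\pi(w)\ll De^{-T}$. Therefore
$$\tr S_I^{2\ell}\leq\sum_w|\tr\pi(w)|\ll D\big(\theta^{2\ell}+(2k)^{2\ell}e^{-T}\big)\ll D\theta^{2\ell},$$
and the lemma follows. \qed

\medskip

We are left with the task of finding a good value of $\Lambda$.

\section{Auxiliary lemmas}\label{aux}

We say that a map $F$ from $G$ to a complex normed space has \emph{degree at most $r$} if $F(z)$ is a polynomial of degree at most $r$ in the entries of $z$ and $\bar z$. The first lemma is a standard inequality of Remez type.

\begin{lemma}\label{remez}
Let $F$ have degree at most $r$, where $r\geq1$, and let $0<\varepsilon<1$. Then
$$m\big(\{z\in G\mid\|F(z)\|<\varepsilon^{c_1r}\sup\|F\|\}\big)\ll\varepsilon .$$
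In particular, $\int_G\log\|F\|\,dm\geq\log\sup\|F\|-O(r)$.
\end{lemma}

\emph{Proof.} After composing with a linear functional we may assume that $F$ is scalar. The Lie algebra of $G$ has a basis consisting of matrices $X$ with eigenvalues in $\{0,\pm2\pi \sqrt{-1}\}$. The product of the corresponding circle subgroups is a local diffeomorphism at the origin, so the image of Lebesgue measure dominates a positive multiple of $m$ near the identity. As $G$ is compact and connected, a convolution power of this image dominates a positive multiple of $m$ everywhere. We obtain a surjective map
$$\Phi:(\mathbb R/\mathbb Z)^N\to G,\qquad \Phi(t)=\exp(t_1X_1)\cdots\exp(t_NX_N),$$
such that $m(E)\ll{\rm vol}(\Phi^{-1}E)$ for all Borel sets $E$. The function $F\circ\Phi$ is a trigonometric polynomial of degree at most $r$ in each variable.

If $f$ is a trigonometric polynomial of degree at most $r$ in one variable and $E\subseteq\mathbb R/\mathbb Z$ has positive measure, then $\sup|f|\leq(C/{\rm vol}(E))^{2r}\sup_E|f|$ with an absolute constant $C$ (see \cite{Na}). So $|f|\geq\varepsilon^{2r}\sup|f|$ outside a set of measure $O(\varepsilon)$. Starting from a point at which $|F\circ\Phi|$ is maximal and varying one coordinate after the other, we get the first claim with $c_1=2N$. The second follows by integration. \qed

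\medskip

The next lemma shows that two alternating words with different first constants cannot agree for all values of the variable. It is important that the bound is linear in $d(u_0v_0^{-1})$.

\begin{lemma}\label{alt}
Let $r\geq1$, let $\epsilon_1,\ldots,\epsilon_r\in\{\pm1\}$ be alternating signs, and let $u_0,\ldots,u_{r-1}$, $v_0,\ldots,v_{r-1}\in G$. Put
$$U(z)=z^{\epsilon_r}u_{r-1}\cdots z^{\epsilon_2}u_1z^{\epsilon_1}u_0,\qquad V(z)=z^{\epsilon_r}v_{r-1}\cdots z^{\epsilon_2}v_1z^{\epsilon_1}v_0 .$$
Then
$$\sup_{z\in G}\|U(z)-V(z)\|\geq c_2^{-r}\,d(u_0v_0^{-1})\prod_{p=1}^{r-1}d(u_p).$$
\end{lemma}

\emph{Proof.} Replacing $z$ by $z^{-1}$ if necessary, we may assume that $\epsilon_1=1$. Let $\mathbf e_1,\ldots,\mathbf e_n$ be the standard basis. For $a,b\in G$ and $|\xi|=1$ take $z=a\,{\rm diag}(\xi,1,\ldots,1,\xi^{-1})\,b$. Up to lower powers of $\xi$ we have $z=\xi\, a\mathbf e_1\mathbf e_1^{\top}b$ and $z^{-1}=\xi\, b^{-1}\mathbf e_n\mathbf e_n^{\top}a^{-1}$. Hence the coefficient of $\xi^r$ in $U(z)$ is $f(a,b)\,\mathbf v\,\mathbf e_1^{\top}bu_0$, where $\mathbf v$ is a unit vector and
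$$f(a,b)=\prod_{\substack{1\leq p<r\\ p\text{ odd}}}(a^{-1}u_pa)_{n1}\prod_{\substack{1\leq p<r\\ p\text{ even}}}(bu_pb^{-1})_{1n}.$$
The coefficient of $\xi^r$ in $V(z)$ is a multiple of $\mathbf v\,\mathbf e_1^{\top}bv_0$, so it annihilates the unit vector $v_0^{-1}b^{-1}\mathbf e_n$. Applying both coefficients to this vector, we find
\begin{equation}\label{lead}
\sup_{z\in G}\|U(z)-V(z)\|\geq|f(a,b)|\cdot|(bu_0v_0^{-1}b^{-1})_{1n}|\qquad(a,b\in G).
\end{equation}

For any $u\in G$ we have $\sup_b|(bub^{-1})_{1n}|\gg d(u)$. To see this, choose orthonormal eigenvectors for two eigenvalues at distance $\gg d(u)$, and let $b$ map their normalized sum and difference to multiples of $\mathbf e_1$ and $\mathbf e_n$. By Lemma \ref{remez},
$$\int_G\log|(bub^{-1})_{1n}|\,dm(b)\geq\log d(u)-O(1),$$
and the same holds for $(a^{-1}ua)_{n1}$. It remains to take logarithms in \eqref{lead} and to integrate over $a$ and $b$. \qed

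\section{Admissible tuples}\label{adm}

For a word $w$, an index $i$ and $z\in G$, let $w_{i,z}$ be the value of $w$ when $g_i$ is replaced by $z$. We call the tuple $(g_1,\ldots,g_k)$ \emph{admissible} if the following two conditions hold for all $L,r\geq1$.

\medskip

(i) If $w$ has length at most $L$, and the letters $g_i^{\pm1}$ occur in it at most $r$ times in total, then
\begin{equation}\label{exchange}
\sup_{z\in G}\|w_{i,z}-1\|\leq k^{c_3rL}\|w-1\|.
\end{equation}

(ii) If $w$ has length at most $L$ and does not reduce to the empty word, then
\begin{equation}\label{girth}
d(w)\geq k^{-c_3L^2}.
\end{equation}

\medskip

Condition (ii) is a version of the bound in \cite{KR} that is uniform in $k$.

\begin{lemma}\label{generic}
A Haar random tuple is admissible with probability $1-O(k^{-2})$.
\end{lemma}

\emph{Proof.} For (i) it suffices to consider words of length exactly $L$. Fix $w$, $i$ and all generators other than $g_i$. Lemma \ref{remez}, applied to $F(z)=w_{i,z}-1$ with $\varepsilon=k^{-6L}$, shows that \eqref{exchange} fails with probability $O(k^{-6L})$. There are at most $k(2k)^L\leq k^{3L}$ pairs $(w,i)$, and we sum over $L$.

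For (ii) we need one tuple at which all words are far from the centre. The unit quaternions $\alpha=(1+2\mathbf i)^2/5$ and $\beta=(1+2\mathbf j)^2/5$ freely generate a subgroup of $\SU(2)/\{\pm1\}$ (see \cite{LPS}). We view them in $\SU(2)\subseteq G$, where they have entries in $\frac15\mathbb Z[\sqrt{-1}]$. Choose distinct positive words $\tau_1,\ldots,\tau_k$ in $\alpha,\beta$, all of the same length $O(\log k)$. The elements $h_i=\tau_i\alpha\beta\alpha^{-1}\tau_i^{-1}$ are again free generators. So a reduced word $w$ of length $L\geq1$, evaluated at $(h_1,\ldots,h_k)$, is a non-scalar matrix over $\mathbb Q(\sqrt{-1})$ with denominator $k^{O(L)}$. Its distance from a given central element $\zeta$ is therefore at least $k^{-O(L)}$.

Now replace $h_i$ by $g_i$, one index at a time, for the at most $L$ indices that occur in $w$. At each step apply Lemma \ref{remez} to $w-\zeta$ with $\varepsilon=k^{-6L}$. The degrees add up to $L$, so $\|w-\zeta\|\geq k^{-6c_1L^2-O(L)}$ outside an event of probability $O(Lk^{-6L})$. We sum over $\zeta$, $w$ and $L$. \qed

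\medskip

From now until the end of Section \ref{rec} we fix an admissible tuple. We let $B$ denote a real number with
\begin{equation}\label{defB}
B\geq c_4\log k ,
\end{equation}
and in this part of the paper implied constants are independent of $c_4$. Condition (ii) alone is enough to deal with very small sets.

\begin{lemma}\label{tiny}
If $Z$ is $(T,B^{10})$-small and $T\leq B^{17}$, then $e(Z)\leq2m(Z)$.
\end{lemma}

\emph{Proof.} Put $s=T/B^{10}\in[1,B^7]$, and suppose that $e(Z)>2m(Z)$. Remove from $Z$ all points of degree at most $2$, and repeat this indefinitely. By \eqref{degree} the remaining set $Z'$ satisfies $e(Z')\geq e(Z)-2m(Z)>0$, and $\deg_{Z'}\geq3$ on $Z'$. Fix $x\in Z'$ and let $r=\lceil2s\rceil$. There are at least $2^r>e^s$ reduced words $w$ of length $r$ with $wx\in Z'$, so two of the points $wx$ lie in the same $T$-cube. This gives a non-empty reduced word of length at most $6s$ within $O(2^{-T})$ of the identity. By \eqref{girth} we get $T\ll s^2\log k$. But $T\geq B^3s^2$, which contradicts \eqref{defB}. \qed

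\section{The deletion lemma}\label{del}

This section treats Case 1 of the introduction. Let $T>B^{17}$ be an integer, and put
\begin{equation}\label{param}
s=\frac{T}{B^{10}}>B^7,\qquad Q=\lceil B^5s\rceil,\qquad R=\Big\lceil\frac{12s}{B^2}\Big\rceil .
\end{equation}
Let $j$ be an integer with $T/2\leq j\leq T$. Let $Y\subseteq G$ be a Borel set whose non-empty intersections with $j$-cubes all have positive measure. We call these intersections \emph{cells}.

Fix an index $i$. Two cells $C,C'$ are \emph{neighbours} if $m(\gamma C\cap C')>0$ for some letter $\gamma$ other than $g_i^{\pm1}$. The \emph{distance} between cells is the distance in the resulting graph, and $N_r(C)$ is the union of the cells within distance $r$ of $C$. Each cell has $O(k)$ neighbours, so
\begin{equation}\label{ballsize}
N_r(C)\text{ consists of at most }k^{2r}\text{ cells.}
\end{equation}

\begin{lemma}\label{deletion}
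Assume that there are at most $e^s$ cells, that each $(j-Q)$-cube contains at most $\exp(4s/B^4)$ of them, and that
\begin{equation}\label{growth}
m(N_r(C))\geq e^{r/(2B)}m(C)
\end{equation}
for all cells $C$ and all integers $0\leq r\leq R$. Then $m(Y\cap g_i^{-1}Y)\leq m(Y)/k$.
\end{lemma}

\emph{Proof.} Suppose that the conclusion fails. Write $y=g_i$ and
$$\sigma=\frac{s}{B^3}>B^4,\qquad r_0=\lceil B^2\rceil,\qquad M=\lceil B^3\rceil,\qquad\rho=e^{-B^6},\qquad\delta=4n\cdot 2^{-j}.$$
Since $s>B^7$ and $j\geq T/2$, we have $4r_0\leq R$, $5R\delta\leq\rho$ and $10R\delta\leq2^{Q-j-1}$. Choose a point $x_C$ in each cell $C$. Cells have diameter at most $\delta/2$, so $m(\gamma C\cap C')>0$ implies $\|\gamma x_C-x_{C'}\|\leq\delta$. For any two cells $C,C'$ at a finite distance $r$ we can therefore fix a word $u(C,C')$ of length $r$, free of the letters $g_i^{\pm1}$, with
\begin{equation}\label{path}
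\|u(C,C')-x_{C'}x_C^{-1}\|\leq r\delta .
\end{equation}

\emph{Step 1: discarding isolated edges.} An \emph{arrow} is a pair of cells $(C,C')$ whose weight $m(yC\cap C')$ is positive; $C$ is its tail and $C'$ its head. The total weight of the arrows exceeds $m(Y)/k$. The arrows with a given tail $C$ have total weight at most $m(C)$, and the same holds for a given head.

For $r\in\{r_0,R\}$ we partition the cells as follows. Go through them in order of decreasing measure. If a cell is within distance $2r$ of a centre chosen earlier, assign it to such a centre; otherwise make it a new centre. Each class has diameter at most $4r$, and none of its cells has larger measure than its centre. The sets $N_r(C)$ belonging to different centres are disjoint, so by \eqref{growth} the centres have total measure at most $e^{-r/(2B)}m(Y)$. This is at most $e^{-B/2}m(Y)$ for $r=r_0$, and at most $e^{-6\sigma}m(Y)$ for $r=R$.

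Attach the threshold $e^{B/4}$ to the classes of the first partition, and $e^{5\sigma}$ to those of the second. Whenever the number of cells in a class that are tails of remaining arrows is positive but below the threshold, discard all arrows with tail in this class. Do the same for heads, and continue as long as possible. Each class is used at most once for tails and once for heads. So the discarded weight is at most
$$2(e^{-B/4}+e^{-\sigma})m(Y)\leq m(Y)/k,$$
and some arrows remain. From now on, tails and heads refer to the remaining arrows. Every tail has at least $e^{B/4}$ tails within distance $4r_0$ and at least $e^{5\sigma}$ tails within distance $4R$. The same is true for heads.

\emph{Step 2: successors.} We claim that for every tail $C$ there is a set of at least $e^{3\sigma}$ tails, which we call its \emph{successors}, with the following properties. Each successor $C'$ is within distance $5R$ of $C$ and satisfies
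\begin{equation}\label{far}
d(x_{C'}x_C^{-1})\geq2\rho,
\end{equation}
and any two distinct successors $C',C''$ satisfy
\begin{equation}\label{sep}
d(x_{C'}x_{C''}^{-1})\geq2^{Q-j}.
\end{equation}

Let $C^*$ be a tail within distance $4R$ of $C$. Suppose that $C_1$ and $C_2$ are within distance $4r_0$ of $C^*$ and that both violate \eqref{far}. The word $u(C_1,C_2)$ has length at most $8r_0$, and \eqref{path} gives
$$d(u(C_1,C_2))\leq4\rho+8r_0\delta\leq5\rho<k^{-c_3(8r_0)^2}.$$
By \eqref{girth} it reduces to the empty word, so $\|x_{C_1}-x_{C_2}\|\leq8r_0\delta$. Hence only $O(r_0^{2n^2})$ cells within distance $4r_0$ of $C^*$ violate \eqref{far}. This is less than $e^{B/4}$, so there is a tail $C'$ within distance $4r_0$ of $C^*$ that satisfies \eqref{far}.

Letting $C^*$ vary and using \eqref{ballsize}, we find at least $e^{5\sigma}k^{-8r_0}\geq e^{4\sigma}$ such tails $C'$, all within distance $5R$ of $C$. For a given $C'$, the cells $C''$ that violate \eqref{sep} lie in $O(1)$ of the $(j-Q)$-cubes. Their number is thus $O(\exp(4s/B^4))$, which is at most $e^\sigma$. A greedy selection proves the claim. In the same way every head has a set of at least $e^{3\sigma}$ successors among the heads. A cell that is both a tail and a head gets one set for each role.

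\emph{Step 3: an approximate relation.} For each tail fix one remaining arrow that leaves it, and for each head fix one that enters it. Start from a fixed tail $C_0$. For $p=0,\ldots,M-1$ choose a successor $C_p'$ of $C_p$, and let $C_{p+1}$ be the other end of the arrow fixed at $C_p'$. Here $C_p$ and $C'_p$ are regarded as tails if $p$ is even, and as heads if $p$ is odd. Put $u_p=u(C_p,C_p')$. By \eqref{path} and \eqref{far},
\begin{equation}\label{step}
\|y^{(-1)^p}u_px_{C_p}-x_{C_{p+1}}\|\leq6R\delta,\qquad d(u_p)\geq\rho .
\end{equation}

There are at least $e^{3\sigma M}>e^s$ sequences of choices, so two of them lead to the same cell $C_M$. We drop the initial steps in which these two sequences agree, and number the remaining $r\leq M$ steps from $0$ again. Writing $v_p$ for the words of the second sequence, we obtain expressions $U(z)$ and $V(z)$ as in Lemma \ref{alt}. The two walks have the same first cell and the same last cell, so \eqref{step} gives
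$$\|U(y)-V(y)\|\leq12MR\delta .$$
They begin with different successors, so \eqref{path} and \eqref{sep} give $d(u_0v_0^{-1})\geq2^{Q-j-1}$.

The word $V(y)^{-1}U(y)$ has length at most $12MR$ and contains the letters $g_i^{\pm1}$ at most $2M$ times. Lemma \ref{alt} and \eqref{exchange} now yield
$$(\rho/c_2)^M\,2^{Q-j-1}\leq\sup_{z\in G}\|U(z)-V(z)\|\leq k^{24c_3M^2R}\cdot48nMR\cdot2^{-j}.$$
Taking logarithms, we obtain
$$B^5s\leq Q\ll M^2R\log k+MB^6\ll B^4s\log k .$$
This contradicts \eqref{defB} if $c_4$ is large enough. \qed

\section{An induction on the size of the set}\label{rec}

We can now bound $e(Z)$ for all small sets. Put $A_0=(c_4\log k)^{10}$ and fix an integer $T_0\geq A_0$. For $A\geq A_0$ let $\Lambda(A)$ be the least number $\Lambda\geq2$ such that $e(Z)\leq\Lambda m(Z)$ for all sets $Z$ that are $(T,A)$-small for some $T\leq T_0$. Clearly $\Lambda(A)\leq k$. If $A>T_0$ there are no such sets, and $\Lambda(A)=2$. We claim that
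\begin{equation}\label{recursion}
\Lambda(B^{10})\leq\frac{\Lambda_1}{1-2/B},\qquad\text{where }\ \Lambda_1=\Big(1+\frac1B\Big)\Lambda(B^{11})+2,
\end{equation}
for all $B$ satisfying \eqref{defB}.

Suppose on the contrary that $T\leq T_0$ and that $Z$ is a $(T,B^{10})$-small set with $(1-2/B)e(Z)>\Lambda_1m(Z)$. By Lemma \ref{tiny} we have $T>B^{17}$, and we define $s$, $Q$, $R$ by \eqref{param}. We shall construct a subset of $Z$ that violates Lemma \ref{deletion}.

First we choose the scale. Let $\mu$ be the probability measure on $Z$ with density $\deg_Z/(2e(Z))$, and let $H_j$ be its Shannon entropy with respect to the partition into $j$-cubes. The sequence $H_j$ is non-negative and non-decreasing, and $H_T\leq s$. Since $\lfloor T/(2Q)\rfloor\geq B^5/4$, there is $j\in\{T,T-Q,T-2Q,\ldots\}$ with $j-Q\geq T/2$ and
$$H_j-H_{j-Q}\leq4s/B^5 .$$
The left hand side is the $\mu$-average of the non-negative function $\log(\mu(K')/\mu(K))$, where $K$ and $K'$ are the $j$-cube and the $(j-Q)$-cube containing a given point. Let $Z_1$ be the set of points of $Z$ at which $\mu(K)>0$ and this function is at most $4s/B^4$. Markov's inequality gives $\mu(Z\setminus Z_1)\leq1/B$, so by \eqref{degree}
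$$e(Z_1)\geq(1-2/B)e(Z)>\Lambda_1m(Z_1).$$
Each $(j-Q)$-cube contains at most $\exp(4s/B^4)$ of the $j$-cubes that meet $Z_1$. Since $j\leq T$, there are at most $e^s$ such $j$-cubes in total.

Next, consider the intersections of $Z_1$ with $j$-cubes that have positive measure. Let $Y$ be a union of some of them that is minimal subject to
$$e(Y)>\Lambda_1m(Y).$$
There is an index $i$ with $m(Y\cap g_i^{-1}Y)>m(Y)/k$. We use the notation of Section \ref{del} for these $j$, $Y$ and $i$, and we verify \eqref{growth}.

Let $C$ be a cell and $0\leq r<R$. By minimality, $e(Y)-e(Y\setminus N_r(C))\geq\Lambda_1m(N_r(C))$. The left hand side is the measure of the edges of $Y$ with an endpoint in $N_r(C)$. Those with label $i$ contribute at most $2m(N_r(C))$, and almost all of the others have both endpoints in $N_{r+1}(C)$. Hence
\begin{equation}\label{lower}
e(N_{r+1}(C))\geq\Big(1+\frac1B\Big)\Lambda(B^{11})\,m(N_r(C)).
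\end{equation}
On the other hand, by \eqref{ballsize} and \eqref{defB} the number of cells in $N_{r+1}(C)$ is at most
$$k^{2R}\leq\exp\Big(\frac{s}{2B}\Big)\leq\exp\Big(\frac{j}{B^{11}}\Big),$$
and $B^{11}\leq j\leq T_0$. So $N_{r+1}(C)$ is $(j,B^{11})$-small, and the left hand side of \eqref{lower} is at most $\Lambda(B^{11})\,m(N_{r+1}(C))$. It follows that $m(N_{r+1}(C))\geq(1+1/B)m(N_r(C))$, which implies \eqref{growth}. Lemma \ref{deletion} now contradicts the choice of $i$, and \eqref{recursion} is proved.

Finally we apply \eqref{recursion} with $B=B_\nu=(c_4\log k)^{(11/10)^\nu}$ for $\nu=0,1,2,\ldots$, noting that $B_\nu^{11}=B_{\nu+1}^{10}$. The product of all the factors $(1+1/B_\nu)/(1-2/B_\nu)$ is $O(1)$, and $B_\nu^{10}>T_0$ for some $\nu\ll\log\log T_0$. Hence $\Lambda(A_0)\ll\log\log T_0$. We record what we have shown.

\begin{prop}\label{prop}
Let $(g_1,\ldots,g_k)$ be admissible and $A_0=(c_4\log k)^{10}$. Then every $(T,A_0)$-small set $Z\subseteq G$ satisfies
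$$\sum_{i=1}^km(Z\cap g_i^{-1}Z)\ll m(Z)\log\log T .$$
\end{prop}

\section{Proof of Theorem \ref{thm1}}\label{end}

Lemma \ref{few} and Proposition \ref{prop} leave room for a few large eigenvalues. To exclude them we use the independence of the generators once more, through the matrix Hoeffding and Chernoff inequalities.

\begin{lemma}\label{tropp}
Let $X_1,\ldots,X_r$ be independent random Hermitian $D\times D$ matrices with $\|X_i\|\leq1$, and let $t>0$.

(a) If all $X_i$ have mean zero, then $\|\sum_iX_i\|\geq t$ has probability at most $2D\exp(-t^2/(8r))$.

(b) If all $X_i$ are positive semidefinite and $\|\sum_i\mathbb EX_i\|\leq\kappa\leq t$, then $\|\sum_iX_i\|\geq t$ has probability at most $D(e\kappa/t)^t$.
\end{lemma}

\emph{Proof.} See \cite[Theorems 1.3 and 1.1]{Tr}. \qed

\medskip

It is enough to bound the matrix $S=S_{\{1,\ldots,k\}}$ in \eqref{defS} for $\omega=1$ and $\omega=\sqrt{-1}$. There are at most $D^{n-1}$ irreducible representations of dimension at most $D$, because each of the $n-1$ Dynkin labels of the highest weight is smaller than the dimension.

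Let $D_0=\exp(c_5(\log k)^{12})$. If $\pi$ is non-trivial, then $\pi(g_i)$ has mean zero. By Lemma \ref{tropp}(a) and a union bound, with probability $1-O(k^{-2})$ we have $\|S\|\ll\sqrt k(\log k)^6$ for all non-trivial $\pi$ of dimension at most $D_0$.

Now let $\pi$ have dimension $D>D_0$, and define $T$ and $\ell$ by \eqref{defT} with $A=A_0$. If $c_5$ is large enough, then
$$\ell\geq4\log k\qquad\text{and}\qquad\ell\gg\frac{\log D}{(\log k)^{11}} .$$
Put $\Lambda=c_6\log_3D$ and $t=c_7(\log k)^{11}$. For a non-empty set $J\subseteq\{1,\ldots,k\}$ let $P_J$ be the orthogonal projection onto the sum of the eigenspaces of $S_J$ whose eigenvalues exceed $12\sqrt{\Lambda|J|}$ in absolute value. It depends only on the $g_i$ with $i\in J$. If the tuple is admissible, then Proposition \ref{prop} and Lemma \ref{few} give
\begin{equation}\label{rank}
\tr P_J\leq3^{-\ell}D .
\end{equation}

Split $\{1,\ldots,k\}$ into two parts whose sizes differ by at most one, split each part in the same way, and continue until only singletons remain. Let $I=J\cup J'$ be one of these $k-1$ splittings. Condition on the $g_i$ with $i\in J$, and assume that \eqref{rank} holds. For $i\in J'$ and either choice of sign, the projections $\pi(g_i)^{\pm1}P_J\pi(g_i)^{\mp1}$ are independent, and by Schur's lemma their mean is the scalar $\tr(P_J)/D$. We apply Lemma \ref{tropp}(b) with $\kappa=k3^{-\ell}\leq2^{-\ell}/e$. For $c_7$ large enough it shows that
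\begin{equation}\label{overlap}
\Big\|\sum_{i\in J'}\pi(g_i)^{\pm1}P_J\pi(g_i)^{\mp1}\Big\|\leq t
\end{equation}
outside an event of probability at most $D2^{-\ell t}\leq D^{-n-4}$. Summing over the splittings, the signs, $\omega$ and $\pi$, we see that the probability that \eqref{rank} holds and \eqref{overlap} fails in some instance is
$$\ll k\sum_{D>D_0}D^{n-1}D^{-n-4}\ll k^{-2}.$$
By Lemma \ref{generic}, the bound \eqref{overlap} therefore holds in all instances with probability $1-O(k^{-2})$. We assume this from now on.

The Cauchy--Schwarz inequality and \eqref{overlap} give $\|P_JS_{J'}\|\leq2\sqrt{t|J'|}$. Writing $P=P_J$, we have
$$\|S_J-PS_JP\|\leq12\sqrt{\Lambda|J|},\qquad\|S_{J'}-(1-P)S_{J'}(1-P)\|\leq4\sqrt{t|J'|}.$$
The matrices $PS_JP$ and $(1-P)S_{J'}(1-P)$ act on orthogonal subspaces, so
$$\|S_I\|\leq\max(\|S_J\|,\|S_{J'}\|)+\big(12\sqrt\Lambda+4\sqrt t\,\big)\sqrt{|I|}.$$
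We iterate this inequality. The sizes $|I|$ decrease geometrically, and $\|S_I\|\leq2$ if $I$ is a singleton. Hence
$$\|S\|\ll\sqrt k\,\big(\sqrt\Lambda+\sqrt t\,\big)\ll\sqrt k\,\Big(\sqrt{\log_3D}+(\log k)^{6}\Big).$$
The excluded events have total probability $O(k^{-2})$, which is at most $1/k$ since $k$ is large. This proves Theorem \ref{thm1}. \qed

\end{document}
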